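# Counting words of minimum length by cutting along spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a cyclic word of minimum length in its orbit under $\operatorname{Aut}F_n$, and let $N(u)$ be the number of cyclic words of that length in the orbit. Lee proved that $N(u)$ is bounded by a polynomial of degree $n(5n-7)/2$ in $|u|$, provided that the generators occurring in $u$ have distinct frequencies. We give a short topological proof that $N(u)\le C_n|u|^{n(n-1)}$. This contains Lee's theorem and needs no hypothesis on frequencies. It follows that Whitehead's algorithm runs in polynomial time in every fixed rank.

## 1. Introduction

Let $F_n$, $n\ge2$, be the free group on $x_1,\dots,x_n$. A *cyclic word* is a cyclically reduced word taken up to cyclic permutation. We call a cyclic word $u$ *minimal* if no automorphism of $F_n$ decreases its length $|u|$. We then write $N(u)$ for the number of cyclic words of length $|u|$ in its orbit. Myasnikov and Shpilrain [15] asked the following.

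**Problem.** *For fixed $n$, does $N(u)$ grow at most polynomially in $|u|$?*

They showed that it does for $n=2$, where Khan [8] later found the sharp linear bound. They also observed that a positive answer makes Whitehead's algorithm run in polynomial time [15, Proposition 3.1]. Kapovich, Schupp and Shpilrain [7] treated generic words. For the worst case in higher rank, the closest result is Lee's.

**Theorem** (Lee [10, Theorem 1.5]). *Let $u$ be minimal. Suppose that no two generators occurring in $u$ occur equally often, $x_i$ and $x_i^{-1}$ being counted together. Then $N(u)$ is bounded by a polynomial of degree $n(5n-7)/2$ in $|u|$.*

Lee's proof reorders chains of Whitehead automorphisms through a long case analysis and a double induction. The sequel [11] uses the same reordering to lower the degree to $2n-3$, under the same hypothesis. Our proof uses neither these chains nor the hypothesis. It takes place in the following setting.

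**Definition 1.1.** A *configuration of type $(g,p)$* consists of a connected sum $M$ of $g$ copies of $S^1\times S^2$, a set $V\subset M$ of $p$ *marked points*, and a finite family $\alpha$ of oriented paths with endpoints in $V$. If $p=0$, then $\alpha$ is instead one homotopically nontrivial oriented closed curve. We allow $\alpha$ to move by homotopies that fix endpoints.

A *sphere* is a piecewise linear 2-sphere embedded in $M\setminus V$. It is *essential* if it bounds no ball in $M$. Its *weight* is the least number of times that $\alpha$ crosses it, over all such homotopies. The essential spheres of least weight are called *shortest*, and $k$ always denotes their weight. A *symmetry* is a homeomorphism of $M$ that fixes $V$ pointwise and preserves the homotopy class of each member of $\alpha$.

For example, let $g=3$, $p=0$ and $\alpha=x_1^2x_2^3x_3^4$. The sphere giving the splitting $\langle x_1\rangle*\langle x_2,x_3\rangle$ is shortest, with $k=2$. Conjugating $x_1$ and $x_2$ by powers of $x_1^2x_2^3$ produces infinitely many others. So shortest spheres must be counted up to symmetry.

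**Theorem 1.2.** *If $k>0$, the shortest spheres form at most $Ck^p$ orbits under symmetries.*

Here and below, $C$ denotes a constant depending only on $g$ and $p$.

**Theorem 1.3.** *There is a constant $C_n$ such that $N(u)\le C_n|u|^{n(n-1)}$ for every nontrivial minimal cyclic word $u$ in $F_n$.*

Since $n(n-1)\le n(5n-7)/2$ for $n\ge2$, this contains Lee's theorem. It also answers the Problem, which to our knowledge has remained open.

The idea is as follows. A minimal word is read off from a system of spheres of least total weight. Such a system contains, or is disjoint from, a shortest sphere (Lemma 2.2). We cut along that sphere and use induction on the rank, so everything depends on Theorem 1.2. Shortest spheres that cross do so in concentric circles. They therefore behave like arcs on a surface, and can be untangled by a symmetry (Lemmas 3.1–3.3). It remains to place the marked points, each of which can move only along a line (Lemma 3.4).

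Several ingredients are borrowed. The 3-manifold model is Whitehead's [16]. Our cutting step is analogous to Lee's splitting of a word at its rarest letters [10, Lemma 4.2]. The uncrossing of cuts follows Dicks and Dunwoody [2], and similar cuts appear in Cashen and Macura [1]. Lemma 2.3 is standard in the theory of minimum cuts [3, 13]. The line in Lemma 3.4 is the analogue of a path found by Dinitz and Vainshtein [4] for finite graphs. Untangling curves by homeomorphisms goes back to Lickorish [12].

## 2. Preliminaries

Fix a configuration with $g\ge1$. Let $G=\pi_1M$, let $\tilde M$ be the universal cover, and let $\tilde V$ be the preimage of $V$. Let $\Omega$ be the union of $\tilde V$ and the set of ends of $\tilde M$. It is a compact subset of the end compactification. A *strand* is a lift of a member of $\alpha$ (a line, if $\alpha$ is closed). It has two endpoints in $\Omega$.

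A *cut* is a clopen set $A\subset\Omega$. Its *weight* $w(A)$ is the number of strands with exactly one endpoint in $A$. We call $A$ *essential* if both $A$ and its complement $A^c$ contain ends. A cut with no ends is finite. We write $A\approx B$ if $A$ and $B$ contain the same ends.

A lift of a sphere divides $\Omega$ into two cuts, its *sides*. These are essential exactly when the sphere is. A *system* $\Sigma$ is a finite set of disjoint essential spheres. Its lifts are the edges of a *dual tree*, whose vertices are the complementary *regions* of $\tilde M$. The *branches* at a region are the sides of its boundary spheres that face away from it.

We call $\alpha$ *tight* for a system if no strand meets a lift twice. This can be arranged by removing backtracks in the dual tree. Hence the weight of a sphere equals the weight of either side of a lift.

A *basis* is a system of $g$ numbered, co-oriented spheres $S_1,\dots,S_g$ with connected complement. That complement is a 3-sphere with $2g$ holes. Each member of $\alpha$ spells a word, with a letter $x_i^{\pm1}$ for each crossing of $S_i$. The list of these words, reduced (cyclically, if $\alpha$ is closed), is the *reading* of the basis. Its total length is the sum of the weights of the $S_i$. The basis is *minimal* if this sum is least possible.

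We use three published results.

**(F1)** *Essential spheres whose lifts have a common side are isotopic in $M\setminus V$.* Such lifts are homologous, hence homotopic, in the simply connected manifold $\tilde M\setminus\tilde V$, and homotopic spheres are isotopic by Laudenbach [9].

We call essential spheres *equivalent* if they are isotopic in $M$, so that they may pass over marked points. By (F1) with $V=\emptyset$, this means that they have lifts with sides $A\approx B$.

**(F2)** *Given a system $\Sigma$ of pairwise non-isotopic spheres, any essential sphere can be isotoped in $M\setminus V$ to be transverse to $\Sigma$, with each of its lifts meeting each lift of $\Sigma$ in at most one circle.* We then call it *normal* to $\Sigma$. This follows from Hatcher's normal form [5, §1]; see also [6, Lemma 7.2].

**(F3)** *For every $m$ there is a number $c(m)$ with the following property. Let $a_1,\dots,a_m$ be disjoint properly embedded arcs in a compact surface $P$, orientable or not, and let $b$ be another properly embedded arc. Then some homeomorphism of $P$, fixing $\partial P$ pointwise, takes $b$ to an arc meeting $\bigcup a_i$ in at most $c(m)$ points.* This is a special case of [14, Theorem 1.2].

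Checking one strand at a time gives the usual inequalities
$$w(A\cap B)+w(A\cup B)\le w(A)+w(B),\qquad w(A\setminus B)+w(B\setminus A)\le w(A)+w(B).\tag{2.1}$$

**Lemma 2.1.** *If $S$ is normal to $\Sigma$, then $\alpha$ can be made tight for $S$ and $\Sigma$ at once.*

*Proof.* Put $\alpha$ in general position with as few points on $S\cup\Sigma$ as possible. Suppose that it is not tight for one of the two systems. Then some subpath of a strand runs from a lift $\sigma$ back to $\sigma$ without meeting the other lifts of that system. Replace it by a path alongside $\sigma$ that crosses each circle of intersection on $\sigma$ at most once. By normality, the new path crosses only those lifts of the other system that separate its endpoints. So the number of points falls, a contradiction. $\square$

**Lemma 2.2.** *Every essential cut has weight at least $k$. Every minimal basis $\Sigma$ either contains a shortest sphere or is disjoint from a separating shortest sphere.*

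*Proof.* A sphere in the holed 3-sphere $M\setminus\Sigma$ that separates the two holes belonging to $S_i$ can replace $S_i$ in the basis. Its weight is therefore at least that of $S_i$. We call this the *exchange property*.

Say that a finite subtree $\Delta$ of the dual tree *carries* a cut $A$ if every branch hanging off $\Delta$ lies in $A$ or in $A^c$. By compactness, every cut is carried by some $\Delta$. Let $k_0$ be the least weight of an essential cut. Choose an essential cut $A$ of weight $k_0$ and a subtree $\Delta$ carrying it, with $\Delta$ as small as possible.

Suppose that $\Delta$ has an edge. For a leaf $R$ of $\Delta$, let $H$ be the side, facing $R$, of the edge of $\Delta$ at $R$. Two leaves give disjoint sets $H$. So we may choose $R$ such that the number $m$ of strands joining $A\cap H$ to $H\setminus A$ is at most $k_0/2$.

This edge is a lift of some $S_i$, and one other lift of $S_i$ bounds $R$. Replacing $A$ by $A^c$ if necessary, assume that the branch behind that other lift lies in $A$. Now $A\cap H$ is a union of branches at $R$ and marked points in $R$. It is thus a side of a sphere in $R$ separating the two lifts of $S_i$, and the exchange property gives $w(A\cap H)\ge w(H)$. Hence $w(A\cup H)\le k_0$ by (2.1), and
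$$w(H\setminus A)=w(H)+2m-w(A\cap H)\le k_0 .$$
The cuts $(A\cup H)^c$ and $H\setminus A$ partition $A^c$, so one of them is essential. The first is carried by $\Delta$ with $R$ removed, and the second by $R$ alone. This contradicts the choice of $\Delta$.

So $\Delta$ is a single vertex, and $A$ is a side of a lift of a sphere $S\subset M\setminus\Sigma$. Thus $k_0=k$ and $S$ is shortest. If $S$ is nonseparating in $M$, it separates the two holes of some $S_i$. Then $S_i$ is shortest by the exchange property. $\square$

The *corners* of two cuts $A,B$ are $A\cap B$, $A\setminus B$, $B\setminus A$ and $(A\cup B)^c$. We say that $A$ and $B$ *cross* if every corner contains an end.

**Lemma 2.3.** (i) *If two cuts of weight $k$ cross, then no strand joins opposite corners, and exactly $k/2$ strands join any two adjacent corners.*

(ii) *If $A_1,A_2,A_3$ have weight at most $k$, and each contains an end lying in neither of the other two, then $w(A_1\cap A_2\cap A_3)=0$.*

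*Proof.* (i) Let $d$ be the number of strands joining opposite corners. The weights of the corners sum to $4k-2d$, and each is at least $k$ by Lemma 2.2. So $d=0$ and every corner has weight $k$. Of the four counts between adjacent corners, any two sharing a corner sum to $k$. So do any two opposite ones, since they make up the weight of one of the given cuts. Hence all four equal $k/2$.

(ii) We have
$$w(A_1\cap A_2\cap A_3)+\sum_i w\Big(A_i\setminus\bigcup_{j\ne i}A_j\Big)\le\sum_i w(A_i).$$
Indeed, a strand counted once on the left is counted on the right. A strand joining two of the four sets on the left is counted twice on each side. Each term in the left-hand sum is at least $k$, and the right side is at most $3k$. $\square$

## 3. Proof of Theorem 1.2

Assume that $k>0$. Fix a maximal system $\Sigma$ of pairwise inequivalent shortest spheres. It has at most $3g$ members, being a system of non-isotopic spheres in $M$. Call a shortest sphere *well placed* if it is normal to $\Sigma$ and, whenever one of its lifts meets a lift of $\Sigma$, their sides cross.

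**Lemma 3.1.** (i) *Every shortest sphere is equivalent to a well placed one.*

(ii) *Let $S$ be well placed, and let $\alpha$ be tight for $S$ and $\Sigma$. On $S$, and on each sphere of $\Sigma$, every circle of $S\cap\Sigma$ bounds two discs that each meet $\alpha$ in $k/2$ points. The circles on each sphere are concentric, and the annuli between them miss $\alpha$.*

*Proof.* (i) Among the normal shortest spheres in the given equivalence class, choose $S$ with the fewest circles in $S\cap\Sigma$. A lift of $S$ and a lift of $\Sigma$ that meet divide $\tilde M$ into four pieces. If $S$ is not well placed, some such piece is compact. Choose a compact piece $Q$ that is minimal under inclusion.

Any further lift of $S$ or $\Sigma$ meeting $Q$ is essential, so it cannot lie inside $Q$. It would meet just one of the two discs bounding $Q$, in a single circle, and would cut off a smaller compact piece. So no further lift meets $Q$. Hence $Q$ is disjoint from its translates and projects to an embedded ball in $M$. Pushing $S$ across this ball gives an equivalent normal sphere with one circle fewer.

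Write $Q\cap\Omega=A\cap H$, where $A$ and $H$ are sides of the lifts of $S$ and $\Sigma$ respectively. The new sphere has side $A\setminus H$. Since $A\cap H$ is finite, both $A\setminus H$ and $H\setminus A$ are essential. By (2.1) and Lemma 2.2, both have weight $k$. So the new sphere is shortest, contrary to the choice of $S$.

(ii) The first assertion follows from Lemma 2.3(i). Since $k>0$, no three such discs on one sphere are disjoint. So the circles are concentric, and the two innermost discs contain all $k$ points. $\square$

**Lemma 3.2.** *Some symmetry takes any given shortest sphere into the equivalence class of a well placed sphere that meets $\Sigma$ in at most $c=c(3g)$ circles.*

*Proof.* Symmetries permute equivalence classes, so we may start with a well placed sphere $S$ that meets $\Sigma$. Make $\alpha$ tight for both. On $S$, and on each sphere of $\Sigma$ that $S$ meets, Lemma 3.1 gives an annulus that misses $\alpha$ and contains all the circles of intersection as core curves.

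Thicken the union of these annuli to a compact 3-manifold $E$ disjoint from $\alpha\cup V$. Then $E$ is a circle bundle over a compact surface $P$ with boundary. The surface $P$ has a square for each circle of intersection and a band for each of the remaining subannuli. The set $S\cap E$ is the preimage of a properly embedded arc $b$, and $\Sigma\cap E$ is the preimage of at most $3g$ disjoint such arcs. Let $\varphi$ be the homeomorphism of $P$ given by (F3).

As $P$ retracts to a graph, the bundle is determined by which loops reverse the fibre. As $E$ is orientable, these are the loops that reverse the orientation of $P$. Thus $E=(\hat P\times S^1)/\tau$, where $\hat P$ is the orientation double cover and $\tau$ acts by the deck transformation on $\hat P$ and by a reflection on $S^1$. The canonical lift of $\varphi$ to $\hat P$ commutes with the deck transformation and fixes $\partial\hat P$. It therefore induces a homeomorphism of $E$ that covers $\varphi$ and fixes $\partial E$. Extend this by the identity to a homeomorphism $f$ of $M$.

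Since $f$ fixes $\alpha\cup V$ pointwise, it is a symmetry. The sphere $f(S)$ meets $\Sigma$ in at most $c$ circles, so a side of its lift crosses the sides of at most $c$ lifts of $\Sigma$. Crossing depends only on ends. Hence a well placed sphere equivalent to $f(S)$ has at most $c$ circles of intersection. $\square$

**Lemma 3.3.** *The well placed spheres that meet $\Sigma$ in at most $c$ circles lie in at most $C$ equivalence classes.*

*Proof.* Call distinct branches $H,H'$ at a region *neighbors* if $H\cup H'\approx B$ for some cut $B$ of weight at most $k$. A branch $H$ has at most two neighbors. Otherwise Lemma 2.3(ii) would give a cut of weight $0$ with the same ends as $H$.

Let $S$ be well placed, with $\alpha$ tight for $S$ and $\Sigma$. If $S$ misses $\Sigma$, it is equivalent to a member of $\Sigma$ by maximality. Otherwise fix a lift of $S$ with side $A$. The lifts of $\Sigma$ divide it into a chain of pieces: a disc, some annuli, and another disc. These lie in the successive regions of a path of length at most $c$ in the dual tree.

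Consider a piece $\Pi$, in a region $R$. Let $U$ be the union of the one or two branches at $R$ whose spheres meet $\Pi$. As $\Pi$ varies, the sets $\Omega\setminus U$ partition $\Omega$.

**Claim.** *One of the cuts $A\setminus U$ and $A^c\setminus U$, call it $B$, has the following property. Either $B$ is finite and $U$ consists of two neighbors, or $B\approx H''$ for a branch $H''$ at $R$ that is a neighbor of each branch in $U$.*

*Proof of the Claim.* Each of the two cuts is bounded by $\Pi$, capped off with discs in $\partial R$. The two cuts use complementary discs. Adding a branch of $U$ to either cut replaces one cap by its complement. By Lemma 3.1(ii), all the cuts so obtained have weight at most $k$.

For at least one of the two cuts, pushing the caps slightly into $R$ gives a sphere whose projection to $M$ is embedded and disjoint from $\Sigma$. This is clear unless there are two caps and they project to the same side of the same sphere of $\Sigma$. In that case their projections are bounded by disjoint circles. So for one of the two cuts they are disjoint or nested, and if they are nested we push the smaller one further. Let $B$ be this cut.

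If $B$ is finite, then $\Pi$ is not a disc, because $S$ is well placed. So $U$ consists of two branches, and they are neighbors since $U\approx B\cup U$.

If $B$ is infinite, the embedded sphere is essential, hence shortest. By maximality it is equivalent to a member of $\Sigma$. Its lift in $R$ therefore divides the ends as some lift of $\Sigma$ does, and hence as the sphere of $\partial R$ lying between the two does. So $B$ or $B^c$ has the same ends as a branch $H''$ at $R$. It cannot be $B^c$, which contains a branch of $U$ together with further ends. Thus $B\approx H''$, and $H\cup H''\approx H\cup B$ for each branch $H$ in $U$. $\square$

Up to the action of $G$, there are at most $6g$ choices for the first directed edge of the path. Given an edge of the path and a piece adjoining it, the Claim leaves boundedly many choices for $U$ and for the ends in $A\setminus U$. So, up to $G$, there are at most $C$ choices for the set of ends in $A$. This set determines the equivalence class of $S$. $\square$

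**Lemma 3.4.** *The shortest spheres equivalent to a given shortest sphere $S$ lie in at most $(17k)^p$ orbits under symmetries.*

*Proof.* For $p=0$ there is nothing to prove, so let $p\ge1$. Let $T$ be the dual tree of $S$, with metric $d$. The group $G$ acts freely and transitively on its edges. A *placement* is a $G$-equivariant map $z$ from $\tilde V$ to the vertices of $T$.

For a directed edge $e$, let $A(e,z)$ consist of the ends on the side to which $e$ points, together with those $y\in\tilde V$ for which $e$ points towards $z(y)$. This differs from a side of $e$ in finitely many points, so it is an essential cut. Its weight is
$$\ell(z)=\sum d\big(z(y),z(y')\big),$$
where the sum is over one strand from each $G$-orbit, with endpoints $y,y'$. By Lemma 2.2, $\ell(z)\ge k$. Let $Z$ be the set of placements with $\ell(z)=k$.

Given a shortest sphere equivalent to $S$, carry it to $S$ by an isotopy of $M$ and record the regions in which the points of $\tilde V$ land. This gives $z\in Z$ such that $A(e,z)$ is a side of a lift of the sphere. By (F1), $z$ determines the sphere up to isotopy in $M\setminus V$. So it suffices to count $Z$ up to symmetries.

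Regard $(V,\alpha)$ as a graph, and take a component $Y$ with $q$ vertices. The strands and $\tilde V$ form a covering graph. Fix a component $X$ of it over $Y$, with stabilizer $K\le G$. If $\gamma\in G$ centralizes $K$, we may replace $z|_X$ by $\gamma z|_X$, extend equivariantly, and leave $z$ unchanged over the other components. This preserves $Z$. It is induced by a symmetry, namely sliding all the vertices of $Y$ around loops corresponding to $\gamma^{-1}$. We show that, up to this operation, $z|_X$ has at most $(17k)^q$ possibilities. Multiplying over the components then proves the lemma.

If $K=1$, then $z$ is constant on $X$, since otherwise making it constant would decrease $\ell$. As $T$ has at most two orbits of vertices, there are at most two possibilities. Assume now that $K\ne1$, so that $X$ is infinite.

**Claim.** *For each vertex $y$ of $X$, the subtree $I_y$ spanned by $\{z(y):z\in Z\}$ is a point, a segment, a ray or a line.*

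*Proof of the Claim.* Otherwise there are distinct edges $e_1,e_2,e_3$ leaving one vertex of $T$, and $z_1,z_2,z_3\in Z$, such that $y\in A(e_i,z_i)$ for each $i$. No two of these three cuts share an end. Their intersection is therefore finite, and it has weight $0$ by Lemma 2.3(ii). As it contains $y$, it contains every vertex of $X$, which is impossible. $\square$

Fix $y$. A spanning tree of $Y$ gives generators of $K$, represented by loops that use each edge at most twice. Each generator therefore moves $z(y)$ by at most $2k$, for every $z\in Z$. By convexity it moves every point of $I_y$ by at most $2k$.

Suppose that $I_y$ has more than $17k$ vertices, and take a segment $J\subset I_y$ of length $17k$. On the points of $J$ at distance at least $2k$ from both endpoints, each generator and its inverse act as translations along $J$ by at most $2k$. The commutator of two generators thus fixes the middle subsegment of length $k$. It fixes an edge, so it is trivial. Hence $K$ is abelian and centralizes itself, so $I_y$ is $K$-invariant. A nontrivial generator then translates $I_y$ by an amount between $1$ and $2k$.

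In either case, we may assume that $z(y)$ is one of at most $17k$ vertices. The spanning tree gives a lift $y'$ of each other vertex of $Y$, with $d(z(y),z(y'))\le k$. By the Claim, this leaves at most $2k+1$ choices for $z(y')\in I_{y'}$. These values determine $z|_X$. $\square$

**Proof of Theorem 1.2.** By Lemmas 3.2 and 3.3, a symmetry takes any shortest sphere into one of at most $C$ equivalence classes. Apply Lemma 3.4 to each class. $\square$

## 4. Proof of Theorem 1.3

**Lemma 4.1.** *Consider a configuration of type $(g,p)$ in which every essential sphere has positive weight. Suppose that the minimal bases have total weight at most $L$, where $L\ge1$. Then they have at most $CL^{g(g+p-1)}$ distinct readings.*

*Proof.* We use induction on $g$. For $g=0$ the only basis is empty. Let $g\ge1$, so that $1\le k\le L$.

Symmetries preserve readings. By Lemma 2.2 and Theorem 1.2, it suffices to consider at most $CL^p$ shortest spheres $S$. For each, we count the readings of the minimal bases that contain $S$ (if $S$ is nonseparating) or are disjoint from $S$ (if it separates).

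Make $\alpha$ tight for $S$ and cut along $S$. Cap off the two boundary spheres with balls, mark their centres, and join the loose ends of $\alpha$ to these centres. A sphere disjoint from $S$ keeps its weight, because tightening the pieces of $\alpha$ within $M\setminus S$ makes $\alpha$ tight for both spheres. An essential sphere in a new manifold can be moved off the balls and is then essential in $M$. So the positivity hypothesis persists.

Each basis under consideration gives a basis of each new manifold. These bases are minimal, since an improvement would also improve the original basis. The original reading is recovered from theirs by concatenation, given a bounded amount of information about numbering and co-orientation.

If $S$ is nonseparating, the new configuration has type $(g-1,p+2)$. By induction, the total exponent of $L$ is
$$p+(g-1)(g+p)=g(g+p-1).$$

If $S$ separates, the types are $(g_1,p_1+1)$ and $(g_2,p_2+1)$, where $g_1,g_2\ge1$, $g_1+g_2=g$ and $p_1+p_2=p$. The total exponent is
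$$p+\sum_i g_i(g_i+p_i)=\sum_i(g_i+1)p_i+g_1^2+g_2^2\le gp+g^2-g,$$
because $g_i+1\le g$ and $2g_1g_2\ge g$. $\square$

**Proof of Theorem 1.3.** Suppose first that $u$ is not conjugate into a proper free factor. (This part of the argument also applies in rank one.) Take the configuration of type $(n,0)$ in which $\alpha$ represents $u$. An essential sphere of weight $0$ would put $u$ in a proper free factor, so there is none.

A basis identifies $\pi_1M$ with $F_n$, so its reading is an automorphic image of $u$. Every image occurs, because the Nielsen generators of $\operatorname{Aut}F_n$ are induced by homeomorphisms of $M$. Hence $N(u)$ is the number of readings of minimal bases. Lemma 4.1, with $L=|u|$, gives the bound.

In general, let $W$ be a free factor of least rank $r$ containing a representative of $u$, and let $v=\phi(u)$ be minimal. The word $v$ labels an immersed loop in the Stallings core graph of $\phi(W)$. This loop crosses every edge, by the choice of $r$. If the graph had more than one vertex, collapsing a maximal tree would give a free basis of a conjugate of $\phi(W)$ in which $v$ is shorter. That basis extends to a free basis of $F_n$, contradicting minimality.

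So $\phi(W)$ is conjugate to the subgroup generated by $r$ of the $x_i$. Every isomorphism from $W$ onto that subgroup extends to an automorphism of $F_n$, so $v$ is a shortest image of $u$ under such isomorphisms. By the first case, each of the $\binom nr$ subgroups contributes at most a constant times $|u|^{r(r-1)}$ words. $\square$

## 5. Limitations

The exponent $n(n-1)$ is not claimed to be sharp. Myasnikov and Shpilrain [15] conjectured $2n-3$. Lee [11] showed that no smaller exponent is possible, and obtained $2n-3$ when the frequencies are distinct. We do not recover that refinement, because Lemma 4.1 pays for the position of a marked point again at every cut. Also, both the exponent and the constant depend on $n$, so the polynomial time bound for Whitehead's algorithm concerns fixed rank only.

## References

1. C. H. Cashen and N. Macura, Line patterns in free groups, *Geom. Topol.* **15** (2011), 1419–1475.
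2. W. Dicks and M. J. Dunwoody, *Groups Acting on Graphs*, Cambridge University Press, 1989.
3. E. A. Dinits, A. V. Karzanov and M. V. Lomonosov, On the structure of a family of minimal weighted cuts in a graph, in *Studies in Discrete Optimization*, Nauka, Moscow, 1976, 290–306.
4. Y. Dinitz and A. Vainshtein, The connectivity carcass of a vertex subset in a graph and its incremental maintenance, *Proc. 26th ACM Symposium on Theory of Computing* (1994), 716–725.
5. A. Hatcher, Homological stability for automorphism groups of free groups, *Comment. Math. Helv.* **70** (1995), 39–62.
6. S. Hensel, D. Osajda and P. Przytycki, Realisation and dismantlability, *Geom. Topol.* **18** (2014), 2079–2126.
7. I. Kapovich, P. E. Schupp and V. Shpilrain, Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups, *Pacific J. Math.* **223** (2006), 113–140.
8. B. Khan, The structure of automorphic conjugacy in the free group of rank two, *Contemp. Math.* **349** (2004), 115–196.
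9. F. Laudenbach, Sur les 2-sphères d'une variété de dimension 3, *Ann. of Math.* **97** (1973), 57–81.
10. D. Lee, Counting words of minimum length in an automorphic orbit, *J. Algebra* **301** (2006), 35–58.
11. D. Lee, A tighter bound for the number of words of minimum length in an automorphic orbit, *J. Algebra* **305** (2006), 1093–1101.
12. W. B. R. Lickorish, A representation of orientable combinatorial 3-manifolds, *Ann. of Math.* **76** (1962), 531–540.
13. L. Lovász, *Combinatorial Problems and Exercises*, 2nd ed., North-Holland, 1993, Problem 6.48.
14. J. Matoušek, E. Sedgwick, M. Tancer and U. Wagner, Untangling two systems of noncrossing curves, *Israel J. Math.* **212** (2016), 37–79; arXiv:1302.6475.
15. A. G. Myasnikov and V. Shpilrain, Automorphic orbits in free groups, *J. Algebra* **269** (2003), 18–27.
16. J. H. C. Whitehead, On equivalent sets of elements in a free group, *Ann. of Math.* **37** (1936), 782–800.
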